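\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\R{{\mathbb R}}
\def\K{{\mathcal K}_n}
\def\C{{\mathcal C}_n}

\begin{document}

\title{Affine measures of asymmetry\\ and the higher-order Godbersen conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The volume of the set of translations for which several homothetic copies of a convex body $K\subset\R^n$ have a common point is a polynomial in the ratios of homothety. Its normalized coefficients are affine invariants which measure the asymmetry of $K$. Schneider conjectured in 2000 that each of them is maximal for simplices. For two copies this is Godbersen's conjecture of 1938.

We prove Schneider's conjecture in all dimensions and for any number of copies. We also show that, among all convex bodies, only simplices give equality in a nontrivial coefficient.

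Finally, we show by an example that the centroid and its dual affine invariant point, the Santal\'o point, can lie at almost opposite ends of a chord.
\end{abstract}

\section{Introduction.}

How far can a convex body be from having a center of symmetry? Gr\"unbaum's survey \cite{Gr} collects many affine invariants which quantify this, and it introduces affine invariant points along the way. Meyer, Sch\"utt and Werner used such points to measure asymmetry \cite{MSW1} and developed a duality theory for them \cite{MSW2}. A recurring expectation in the subject is that the simplex, and nothing else, is the least symmetric body.

The model result concerns the centroid. If it is at the origin, then $-K\subset nK$. It follows that $V(-K,K[n-1])\le n|K|$, and equality holds only for simplices. Godbersen \cite{Go} conjectured in 1938 that, more generally,
\begin{equation}\label{god}
V(-K[k],K[n-k])\le\binom nk|K|,
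\end{equation}
with equality for $0<k<n$ only for simplices. Summing over $k$ with binomial weights gives the inequality of Rogers and Shephard \cite{RS} for the difference body. Kotrbat\'y and Mouamine \cite{KM} recently proved (\ref{god}) and settled the equality case for polytopes.

Schneider \cite{S70} extended the Rogers--Shephard inequality from two copies of $K$ to $p+1$ copies. In \cite[p.~537]{S00} he conjectured that this extension also holds term by term. Let $\Delta_p:\R^n\to(\R^n)^p$ be the diagonal embedding and let $\iota_i$ be the embedding onto the $i$-th factor. The conjecture says that for $j_0+\dots+j_p=n$,
\begin{equation}\label{sch}
V\big(-\Delta_pK[n-j_0],\iota_1K[n-j_1],\dots,\iota_pK[n-j_p]\big)
\le\frac{(n!)^p}{(np)!}\binom{n}{j_0,\dots,j_p}|K|^p .
\end{equation}
Kotrbat\'y \cite{Ko} arrived at it again and added that equality should characterize simplices as soon as two of the $j_i$ are nonzero.

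The case $j_0=\dots=j_p=1$ of (\ref{sch}) goes back to Janson's work on random coverings \cite{Ja}. The inequality is also known for anti-blocking bodies \cite{Ko}. Fry\v s and Kotrbat\'y \cite{FK} proved it for $n\le3$, for symmetric bodies, for bodies of constant width when $n\le 6$, and on average over $j$. They leave the general case open, as well as the equality case even of Janson's inequality.

Theorem \ref{main} proves (\ref{sch}) and characterizes equality among all convex bodies. The inequality has a short proof. It rests on the monotonicity of mixed volumes, an idea due for $p=1$ to \cite{KM}.

Most of the work goes into the equality case. Equality in the monotonicity of mixed volumes is delicate for bodies that are not polytopes, and we avoid any analysis of the boundary. Instead, we use the inequalities of Minkowski and of Alexandrov and Fenchel to turn the single numerical equality into identities between functions of an arbitrary convex set. These identities can be multiplied, and multiplying them reduces every case to the classical one about the centroid. This gives Theorem \ref{char}. The multiplication is Alesker's product of valuations \cite{Al}; the little we need of it is proved here.

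Section 3 contains the lemmas and Section 4 the main theorems. In Section 5 we deduce two further conjectures stated in \cite{FK}. There we also determine, up to a constant in the error term, how far apart the centroid and the Santal\'o point can be (Theorem \ref{far}). We do not settle the related conjectures of F\'ary and R\'edei; see Remark \ref{open}.

\section{Notation and Background material.}

Throughout, $n\ge2$. We write $\C$ for the set of nonempty compact convex subsets of $\R^n$, and $\K$ for those with nonempty interior. Volume is denoted by $|\cdot|$, the support function of $M$ by $h_M$, and its surface area measure by $S_M$. The centroid of $K\in\K$ is $g(K)$.

The mixed volume $V$ is always taken in the ambient space of its arguments, and $M[k]$ means that $M$ is repeated $k$ times. The following facts are in \cite[Chapters 5 and 7]{SB}. Mixed volumes are symmetric, Minkowski linear, continuous, and monotone under inclusion. A mixed volume is positive if and only if its arguments contain segments with linearly independent directions. Moreover,
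\[
V(M[n-1],L)=\frac1n\int_{S^{n-1}}h_L\,dS_M .
\]
Minkowski's inequality states that for $M,L\in\K$,
\begin{equation}\label{mink}
V(M[n-1],L)\ge|M|^{\frac{n-1}n}|L|^{\frac1n},
\end{equation}
with equality only if $M$ and $L$ are homothetic. The Alexandrov--Fenchel inequality states that for compact convex sets $A,B$ and any list $\mathcal L$ of further ones of the right length,
\begin{equation}\label{AF}
V(A,B,\mathcal L)^2\ge V(A,A,\mathcal L)\,V(B,B,\mathcal L).
\end{equation}

If $K\in\K$ and $g(K)=0$, then for all $u\in S^{n-1}$,
\begin{equation}\label{MR}
h_K(-u)\le n\,h_K(u).
\end{equation}
Equality holds only if $K$ is a pyramid whose base has outer normal $u$. This is the theorem of Minkowski and Radon; see \cite[\S34]{BF} and \cite[\S6.1]{Gr}.

A multi-index $\alpha=(\alpha_1,\dots,\alpha_q)$ has nonnegative integer entries, and its length $q$ may vary. We put $|\alpha|=\sum\alpha_i$ and $\alpha!=\prod\alpha_i!$. We write $e_i$ for the unit multi-indices, $1^k=(1,\dots,1)$ for $k$ ones, and $(\beta,\lambda)$ for the concatenation of $\beta$ and $\lambda$. For $t\in[0,\infty)^q$ we set
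\[
t^{n-\alpha}=\prod_{i=1}^q t_i^{n-\alpha_i},\qquad b_\alpha=\prod_{i=1}^q\binom n{\alpha_i}.
\]
We call $\alpha$ \emph{mixed} if at least two of its entries are nonzero.

For $K\in\K$ let $K(t)=t_1K\times\dots\times t_qK=\sum_i t_i\,\iota_iK$. Let $\pi(x_1,\dots,x_q)=(x_2-x_1,\dots,x_q-x_1)$. For $q\ge2$ the set
\[
\pi K(t)=\Big\{(z_2,\dots,z_q):\ t_1K\cap\bigcap_{i=2}^q(t_iK-z_i)\ne\emptyset\Big\}
\]
equals $-t_1\Delta_{q-1}K+\sum_{i=2}^qt_i\,\iota_{i-1}K$. Each summand is $n$-dimensional, so its volume has the form
\begin{equation}\label{w}
|\pi K(t)|=\sum_{|j|=n}w_j(K)\,t^{n-j}.
\end{equation}
With $q=p+1$ and the indices shifted by one, $w_j(K)$ is $(np)!/\prod(n-j_i)!$ times the mixed volume in (\ref{sch}). Thus (\ref{sch}) reads
\[
w_j(K)\le b_j\,|K|^{q-1}.
\]
Schneider \cite{S70} showed that for a simplex $K$,
\begin{equation}\label{simp}
|\pi K(1,\dots,1)|=\binom{nq}n|K|^{q-1}.
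\end{equation}

We will use several times that a coefficient of a polynomial of bounded degree is a fixed linear combination of its values at finitely many points with positive coordinates. In particular, taking a coefficient commutes with integration.

\section{Diagonal mixed volumes.}

In this section $K\in\K$ is fixed and $|K|=1$. We write $\Delta$ for the diagonal embedding when its target is clear. For a multi-index $\alpha$ with entries at most $n$, let $\mathcal L_\alpha$ be the list $\iota_1K[n-\alpha_1],\dots,\iota_qK[n-\alpha_q]$.

\begin{definition}
Let $|\alpha|=k\le n$. For $M_1,\dots,M_k\in\C$ put
\[
\psi_\alpha(M_1,\dots,M_k)=c_\alpha\,V(\Delta M_1,\dots,\Delta M_k,\mathcal L_\alpha),
\qquad c_\alpha=\frac{(nq)!}{(n!)^q}\,\frac{\alpha!}{k!}.
\]
We write $\psi_\alpha(M)$ when all $M_i$ equal $M$. An equality $\psi_\alpha=\psi_\beta$ means equality as functions of $M\in\C$.
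\end{definition}

The constants are chosen so that
\begin{equation}\label{gen}
|\Delta M+K(t)|=\sum_{|\alpha|\le n}b_\alpha\,\psi_\alpha(M)\,t^{n-\alpha}.
\end{equation}
For $q=1$ we get $\psi_k(M)=V(M[k],K[n-k])$. If $\alpha=0$, then $\psi_\alpha=1$. The function $\psi_\alpha$ does not change when the entries of $\alpha$ are permuted.

\medskip
The first lemma describes the two highest degrees.

\begin{lemma}\label{top}
Let $q\ge2$.

(i) If $|j|=n$, then $\psi_j(M)=|M|\,w_j(K)/b_j$.

(ii) If $|\alpha|=n-1$, there is a continuous, positively $1$-homogeneous function $f_\alpha$ on $\R^n$ such that $\psi_\alpha(M)=\frac1n\int f_\alpha\,dS_M$ for all $M\in\C$.
\end{lemma}

\begin{proof}
For $z\in\pi K(t)$ let $R_z=t_1K\cap\bigcap_{i\ge2}(t_iK-z_i)$. The linear map $x\mapsto(x_1,\pi x)$ has determinant $1$. Hence, for $s\ge0$,
\[
|s\Delta M+K(t)|=\int_{\pi K(t)}|sM+R_z|\,dz .
\]
The coefficient of $s^n$ on the right is $|M|\,|\pi K(t)|$. Comparing with (\ref{w}) and (\ref{gen}) gives (i).

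The coefficient of $s^{n-1}$ is $\int H_t\,dS_M$, where $H_t(u)=\int_{\pi K(t)}h_{R_z}(u)\,dz$. Each $H_t$ is continuous and positively $1$-homogeneous. Taking the coefficient of $t^{n-\alpha}$ gives (ii), with $f_\alpha$ a linear combination of finitely many $H_t$.
\end{proof}

The next lemma allows us to multiply identities. In the language of \cite{Al}, $\psi_\alpha$ is the product of the valuations $\psi_{\alpha_1},\dots,\psi_{\alpha_q}$, and the lemma expresses that this product is associative.

\begin{lemma}\label{subst}
Let $\beta,\gamma,\lambda$ be multi-indices with $|\beta|=|\gamma|\le n-|\lambda|$.

(i) If $\psi_\beta=\psi_\gamma$, then $\psi_{(\beta,\lambda)}=\psi_{(\gamma,\lambda)}$.

(ii) $\psi_{(0,\lambda)}=\psi_\lambda$.
\end{lemma}

\begin{proof}
Let $\beta$ and $\lambda$ have lengths $r$ and $r'$, and let $t\in[0,\infty)^r$, $s\in[0,\infty)^{r'}$. For $y\in\Delta_{r'}M+K(s)$ put
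\[
M_y=\{x\in M:\ y-\Delta_{r'}x\in K(s)\}\in\C .
\]
The section of $\Delta_{r+r'}M+K(t)\times K(s)$ over $y$ is $\Delta_rM_y+K(t)$. We integrate its volume over $y$, apply (\ref{gen}) on both sides, and take the coefficient of $t^{n-\beta}$. After dividing by $b_\beta$ we get
\[
\sum_{|\mu|\le n-|\beta|} b_\mu\,\psi_{(\beta,\mu)}(M)\,s^{n-\mu}=\int_{\Delta_{r'}M+K(s)}\psi_\beta(M_y)\,dy .
\]
The right side depends on $\beta$ only through the function $\psi_\beta$. This proves (i). For $\beta=(0)$ it equals $|\Delta_{r'}M+K(s)|$, which proves (ii).
\end{proof}

We now compare the two sets
\[
B=\Delta K\quad\subset\quad A=K^q=\iota_1K+\dots+\iota_qK .
\]
For $1\le k=|\alpha|\le n$ and $M_2,\dots,M_k\in\C$, define the \emph{defect}
\begin{equation}\label{def}
\delta_\alpha(M_2,\dots,M_k)=c_\alpha\big[V(A,\Delta M_2,\dots,\Delta M_k,\mathcal L_\alpha)-V(B,\Delta M_2,\dots,\Delta M_k,\mathcal L_\alpha)\big].
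\end{equation}

\begin{lemma}\label{rec}
We have $\delta_\alpha\ge0$, and
\begin{equation}\label{step}
\delta_\alpha(M_2,\dots,M_k)=\sum_{i:\,\alpha_i>0}\frac{\alpha_i}k\,\psi_{\alpha-e_i}(M_2,\dots,M_k)-\psi_\alpha(K,M_2,\dots,M_k).
\end{equation}
Consequently $\psi_\alpha(K)\le1$ whenever $|\alpha|\le n$.
\end{lemma}

\begin{proof}
The defect is nonnegative because $B\subset A$. Expand the first term of (\ref{def}) using $A=\sum\iota_iK$. If $\alpha_i=0$, the $i$-th summand contains the $n$-dimensional set $\iota_iK$ exactly $n+1$ times, so it vanishes. If $\alpha_i>0$, adding $\iota_iK$ to $\mathcal L_\alpha$ gives $\mathcal L_{\alpha-e_i}$, and $c_\alpha/c_{\alpha-e_i}=\alpha_i/k$. This proves (\ref{step}).

With all $M_i=K$, we see that $\psi_\alpha(K)$ is at most an average of the numbers $\psi_{\alpha-e_i}(K)$. The last claim follows by induction on $k$, starting from $\psi_0=1$.
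\end{proof}

The following two lemmas show that one vanishing defect forces many others to vanish. The first half of the next proof is the representation of monotone valuations of degree $n-1$ due to Firey and McMullen \cite{Mc}.

\begin{lemma}\label{first}
Let $q\ge2$, $|j|=n$ and $\psi_j(K)=1$. Then $\delta_j$ vanishes identically.
\end{lemma}

\begin{proof}
By Lemma \ref{top}(i), $\psi_j(M)=|M|$. By polarization, $\psi_j(M_1,\dots,M_n)=V(M_1,\dots,M_n)$. Put
\[
\Phi(M)=\sum_{i:\,j_i>0}\frac{j_i}n\,\psi_{j-e_i}(M).
\]
Lemma \ref{rec} gives $\Phi(K)\le1$ and
\begin{equation}\label{dom}
\delta_j(M[n-1])=\Phi(M)-V(M[n-1],K)\ge0\qquad\text{for all }M\in\C .
\end{equation}
Thus $\Phi(K)=1$. The function $\Phi$ is monotone under inclusion. By Lemma \ref{top}(ii), $\Phi(M)=\frac1n\int f\,dS_M$ with $f$ continuous and positively $1$-homogeneous.

We claim that $f$ is a support function. Let $u,v$ be linearly independent and let $w=-u-v$. In the plane spanned by $u$ and $v$ there is a triangle $T$ with outer normals $u,v,w$ and side lengths $\|u\|,\|v\|,\|w\|$. Let $I$ be its side with normal $w$, and let $Q$ be a unit cube in the orthogonal complement of the plane. As $r\to\infty$,
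\begin{align*}
n\,\Phi(T+rQ)&=r^{n-2}\big(f(u)+f(v)+f(w)\big)+O(r^{n-3}),\\
n\,\Phi(I+rQ)&=r^{n-2}\big(f(-w)+f(w)\big).
\end{align*}
Since $I\subset T$, we get $f(u+v)\le f(u)+f(v)$. By continuity this holds for all $u,v$. Hence $f=h_L$ for some $L\in\C$, and $\Phi(M)=V(M[n-1],L)$.

Applying (\ref{dom}) to $(n-1)$-dimensional sets $M$ shows that every width of $L$ is at least the corresponding width of $K$. So $L\in\K$. By (\ref{dom}) with $M=L$, and by (\ref{mink}),
\[
|L|\ge V(L[n-1],K)\ge|L|^{\frac{n-1}n},
\]
so $|L|\ge1$. On the other hand,
\[
1=\Phi(K)=V(K[n-1],L)\ge|L|^{\frac1n}.
\]
Therefore $|L|=1$ and equality holds in (\ref{mink}), so $L$ is a translate of $K$. Thus $\delta_j(M[n-1])=0$ for all $M$. As $\delta_j$ is symmetric and Minkowski linear in each argument, it vanishes identically by polarization.
\end{proof}

\begin{lemma}\label{down}
Let $2\le k=|\alpha|\le n$ and suppose that $\delta_\alpha$ vanishes identically. Then so does $\delta_{\alpha-e_i}$, for every $i$ with $\alpha_i>0$.
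\end{lemma}

\begin{proof}
Fix $M_3,\dots,M_k\in\K$ and write
\[
[X,Y]=V(X,Y,\Delta M_3,\dots,\Delta M_k,\mathcal L_\alpha).
\]
First we check that $[B,B]>0$. Choose disjoint subsets $E_1,\dots,E_q$ of a basis of $\R^n$, where $E_i$ has $\alpha_i$ elements. The vectors $\Delta x$ with $x\in\bigcup E_i$, together with the vectors $\iota_ix$ with $x$ a basis vector outside $E_i$, form a basis of $\R^{nq}$. This provides the required independent segments.

The hypothesis with $M_2=K$ says that $[A,B]=[B,B]$. By (\ref{AF}),
\[
[B,B]^2=[A,B]^2\ge[A,A]\,[B,B],
\]
and therefore $[A,A]\le[B,B]=[B,A]$. Hence
\[
\sum_{i=1}^q\big([A,\iota_iK]-[B,\iota_iK]\big)=[A,A]-[B,A]\le0 .
\]
Each term on the left is nonnegative, because $B\subset A$. So each term is zero. For $\alpha_i>0$, the $i$-th term equals $\delta_{\alpha-e_i}(M_3,\dots,M_k)/c_{\alpha-e_i}$. By continuity the conclusion extends to all $M_3,\dots,M_k\in\C$.
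\end{proof}

The last lemma is the classical case $k=1$ of (\ref{god}). We recall its proof.

\begin{lemma}\label{one}
If $V(-K,K[n-1])=n$, then $K$ is a simplex.
\end{lemma}

\begin{proof}
We may assume that $g(K)=0$. The hypothesis reads
\[
\int h_K(-u)\,dS_K(u)=n\int h_K(u)\,dS_K(u).
\]
So equality holds in (\ref{MR}) for every $u$ in the support of $S_K$. For each such $u$, the body $K$ is a pyramid of height $(n+1)h_K(u)$ over a facet with normal $u$. As $|K|=1$, this gives $h_K(u)\,S_K(\{u\})=n/(n+1)$. Since $\int h_K\,dS_K=n$, the support of $S_K$ consists of $n+1$ points. Thus $K$ is a simplex.
\end{proof}

\section{The main theorems.}

The first theorem is the conjecture of Schneider, together with the equality statement conjectured in \cite{Ko}.

\begin{theorem}\label{main}
Let $K\in\K$, let $q\ge2$, and let $j=(j_1,\dots,j_q)$ with $|j|=n$. Then
\[
w_j(K)\le\binom n{j_1}\cdots\binom n{j_q}\,|K|^{q-1}.
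\]
Equivalently, (\ref{sch}) holds. If $j$ is mixed, equality holds if and only if $K$ is a simplex.
\end{theorem}

If $j$ is not mixed, equality holds for every $K$. For mixed $j$, the ratio $w_j(K)/(b_j|K|^{q-1})$ is thus a continuous affine invariant of $K$ whose maximal value $1$ is attained exactly at simplices.

The second theorem explains why all the equality cases coincide.

\begin{theorem}\label{char}
Let $K\in\K$ with $|K|=1$. The following are equivalent.

(i) $K$ is a simplex.

(ii) $\psi_j(K)=1$ for some mixed $j$ with $|j|=n$.

(iii) For every $\alpha$ with $|\alpha|\le n$ and every $M\in\C$,
\[
\psi_\alpha(M)=V\big(M[\,|\alpha|\,],K[n-|\alpha|\,]\big).
\]
\end{theorem}

\subsection{Proof of the inequality in Theorem \ref{main}.}

Both sides are homogeneous of degree $n(q-1)$ in $K$, so we may assume that $|K|=1$. By Lemmas \ref{top}(i) and \ref{rec},
\[
\frac{w_j(K)}{b_j}=\psi_j(K)\le1 .
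\]
If $K$ is a simplex, then by (\ref{simp}) and Vandermonde's identity,
\[
\sum_{|j|=n}w_j(K)=\binom{nq}n=\sum_{|j|=n}b_j .
\]
So a simplex gives equality for every $j$. That no other body gives equality for a mixed $j$ is the implication (ii)$\Rightarrow$(i) of Theorem \ref{char}. \hfill$\Box$

\subsection{Proof of Theorem \ref{char}.}

(i)$\Rightarrow$(ii) was just shown.

\medskip
(ii)$\Rightarrow$(iii). By Lemmas \ref{first} and \ref{down}, $\delta_\alpha$ vanishes identically for every nonzero $\alpha\le j$, where the order is taken entry by entry.

Let $1\le k\le n$ and $M\in\C$. We start from $\psi_j(K[n-k],M[k])$ and apply (\ref{step}) $n-k$ times, each time removing one copy of $K$. This gives
\[
\psi_j(K[n-k],M[k])=\sum_{\alpha\le j,\ |\alpha|=k}p_\alpha\,\psi_\alpha(M),
\qquad p_\alpha=\binom nk^{-1}\prod_{i}\binom{j_i}{\alpha_i}.
\]
Indeed, the weights in (\ref{step}) describe drawing balls without replacement from an urn with $j_i$ balls of color $i$. All we need is that the $p_\alpha$ are positive and sum to $1$.

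Since $\psi_j(M)=|M|$, the left side equals $V(M[k],K[n-k])=\psi_k(M)$. Hence
\begin{equation}\label{key}
\psi_k=\sum_{\alpha\le j,\ |\alpha|=k}p_\alpha\,\psi_\alpha\qquad(1\le k\le n).
\end{equation}

We show by induction on $k$ that $\psi_k=\psi_{1^k}$. For $k=1$ there is nothing to prove. Let $2\le k\le n$ and consider a multi-index $\alpha$ occurring in (\ref{key}).

If $\alpha$ is not mixed, then $\psi_\alpha=\psi_k$ by Lemma \ref{subst}(ii).

If $\alpha$ is mixed, all its entries are smaller than $k$. By the induction hypothesis and Lemma \ref{subst}, we may delete the zero entries and replace each remaining entry $\alpha_i$ by $1^{\alpha_i}$. Thus $\psi_\alpha=\psi_{1^k}$.

So (\ref{key}) becomes
\[
\psi_k=(1-\theta)\,\psi_k+\theta\,\psi_{1^k},
\]
where $\theta$ is the total weight of the mixed $\alpha$. As $j$ is mixed and $k\ge2$, there is a mixed $\alpha\le j$ with $|\alpha|=k$. Therefore $\theta>0$ and $\psi_k=\psi_{1^k}$, which completes the induction.

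Now let $\alpha$ be any multi-index with $1\le|\alpha|\le n$. The same replacement of entries gives $\psi_\alpha=\psi_{1^{|\alpha|}}=\psi_{|\alpha|}$. This is (iii); the case $\alpha=0$ is trivial.

\medskip
(iii)$\Rightarrow$(i). Take $\alpha=(n-1,1)$. Then $\psi_\alpha(K)=1$, so $w_\alpha(K)=n^2$ by Lemma \ref{top}(i). By (\ref{w}), $w_\alpha(K)$ is the coefficient of $t_1t_2^{n-1}$ in $|t_2K-t_1K|$, which is $nV(-K,K[n-1])$. Thus $V(-K,K[n-1])=n$, and $K$ is a simplex by Lemma \ref{one}. \hfill$\Box$

\section{Examples and consequences.}

{\bf The inequalities of Godbersen and Janson.}
The choices $q=2$ and $j=1^n$ in Theorem \ref{main} give the following.

\begin{corollary}
Let $K\in\K$. Equality in (\ref{god}) for a single $k$ with $0<k<n$ holds only if $K$ is a simplex. The same is true of equality in Janson's inequality
\[
V\big(-\Delta_{n-1}K[n-1],\iota_1K[n-1],\dots,\iota_{n-1}K[n-1]\big)\le\frac{(n!)^n}{(n^2-n)!}\,|K|^{n-1}.
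\]
\end{corollary}

\noindent
{\bf Higher-order difference bodies.}
The two parts of the next corollary are Conjectures 1.2 and 1.8 of \cite{FK}. The first originates in \cite{Ko}. The second extends a conjecture of Artstein-Avidan and Putterman \cite{AP}.

\begin{corollary}
Let $K\in\K$ and $p\ge1$.

(i) For $0\le k\le n$,
\[
V(-\Delta_pK[k],K^p[np-k])\le\binom nk|K|^p .
\]
If $p\ge2$ and $k\ge1$, equality holds if and only if $K$ is a simplex.

(ii) For $0<\tau<1$, the ratio $|(1-\tau)K^p-\tau\Delta_pK|/|K|^p$ is maximal if and only if $K$ is a simplex.
\end{corollary}

\begin{proof}
Let $q=p+1$. For (i), set $t_2=\dots=t_q=1$ in (\ref{w}) and take the coefficient of $t_1^k$. By Theorem \ref{main},
\[
\binom{np}kV(-\Delta_pK[k],K^p[np-k])=\sum_{j_1=n-k}w_j(K)\le\binom nk\binom{np}k|K|^p .
\]
If $p\ge2$ and $k\ge1$, the sum contains a mixed $j$. For (ii), apply Theorem \ref{main} to each term of (\ref{w}) with $t=(\tau,1-\tau,\dots,1-\tau)$.
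\end{proof}

\noindent
{\bf The centroid and the Santal\'o point.}
The Santal\'o point $s(K)$ is the unique minimizer of $x\mapsto|(K-x)^\circ|$. It is characterized by $g\big((K-s(K))^\circ\big)=0$, so $g$ and $s$ are dual in the sense of \cite{MSW2}.

If $g(K)\ne s(K)$, let $d(K)$ be the distance between the two points divided by the length of the chord of $K$ through them. Otherwise let $d(K)=0$. This invariant was studied in \cite{MSW1}, where bodies are constructed for which it stays above a positive constant as $n\to\infty$. For the centers of the John and L\"owner ellipsoids, the optimal order was found by Mordhorst \cite{Mo}.

The next theorem gives the optimal order for $g$ and $s$. It is independent of the previous sections. As in \cite{MSW1}, the example is the convex hull of two symmetric bodies lying in parallel hyperplanes.

\begin{theorem}\label{far}
For $n\ge3$,
\[
1-\frac{141}{n-2}\le\sup_{K\in\K}d(K)\le1-\frac2{n+1}.
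\]
\end{theorem}

\begin{proof}
Apply (\ref{MR}) to $K-g(K)$ and to $(K-s(K))^\circ$. It gives $x-K\subset n(K-x)$ for $x=g(K)$ and for $x=s(K)$. So each of these points is at least a fraction $1/(n+1)$ of the chord away from both of its ends. This is the upper bound.

For the lower bound, let $k=\lfloor(n-1)/2\rfloor$ and let $B_1^2$ be the unit ball of $\ell_1^2$. For $0\le t\le1$ put
\[
D_t=(10+4t)\,[-1,1]^2+(5-5t)\,B_1^2 .
\]
The body $x[-1,1]^2+yB_1^2$ has area $4x^2+8xy+2y^2$, and its polar has area $4/((x+y)(2x+y))$. Hence $|D_t|=a(t)$ and $|D_t^\circ|=4/b(t)$, where
\[
a(t)=850-20t-46t^2,\qquad b(t)=375+20t-3t^2 .
\]
On $[0,1]$ we have $a'/a\le-2/85$ and $b'/b\ge1/28$.

Let $K_t=D_t^k$ if $n$ is odd, and $K_t=D_t^k\times[-1,1]$ if $n$ is even. Then $K_t=(1-t)K_0+tK_1$, so
\[
K=\{(x,t):\ 0\le t\le1,\ x\in K_t\}
\]
is a convex body in $\R^n$. It is invariant under $(x,t)\mapsto(-x,t)$. Therefore $g(K)=(0,t_g)$ and $s(K)=(0,t_s)$ lie on the chord $\{0\}\times[0,1]$.

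The number $t_g$ is the mean of the density on $[0,1]$ proportional to $a^k$. Integration by parts gives
\[
\frac{2k}{85}\int_0^1t\,a^k\,dt\le-\int_0^1t\,(a^k)'\,dt\le\int_0^1a^k\,dt ,
\]
so $t_g\le85/(2k)$.

A point $(y,r)$ lies in $(K-(0,t))^\circ$ if and only if
\[
h_{K_0}(y)-rt\le1\qquad\text{and}\qquad h_{K_1}(y)+r(1-t)\le1 .
\]
For fixed $y$, these $r$ form an interval of length $(1-h_{K_t}(y))_+/(t(1-t))$. Thus
\[
|(K-(0,t))^\circ|=\frac{|K_t^\circ|}{n\,t(1-t)} .
\]
The polar of a product of an $l$-dimensional and an $m$-dimensional body has volume $\binom{l+m}{l}^{-1}$ times the product of the polar volumes. So $|K_t^\circ|$ is a constant multiple of $b(t)^{-k}$, and $t_s$ maximizes $t(1-t)b(t)^k$. It follows that
\[
\frac1{1-t_s}=\frac1{t_s}+k\,\frac{b'(t_s)}{b(t_s)}\ge\frac k{28}.
\]
Altogether, $d(K)\ge t_s-t_g\ge1-141/(2k)\ge1-141/(n-2)$.
\end{proof}

\begin{remark}\label{open}
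Two other measures of symmetry discussed in \cite[Section 5]{MSW2} are
\[
\max_x\frac{|K\cap(2x-K)|}{|K|}\qquad\text{and}\qquad\min_x\frac{|\mathrm{conv}(K\cup(2x-K))|}{|K|}.
\]
The simplex is expected to be extremal for both, a problem that goes back to F\'ary and R\'edei \cite{FR}; see also \cite{Gr}. A weighted form of the second conjecture implies (\ref{god}) \cite{AEFO}. Neither conjecture follows from our results, since both depend on the choice of a center, which mixed volumes do not see.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{Al} {\sc S. Alesker}, {\em The multiplicative structure on continuous polynomial valuations}, Geom. Funct. Anal. {\bf 14} (2004), 1--26.

\bibitem{AEFO} {\sc S. Artstein-Avidan, K. Einhorn, D. Florentin and Y. Ostrover}, {\em On Godbersen's conjecture}, Geom. Dedicata {\bf 178} (2015), 337--350.

\bibitem{AP} {\sc S. Artstein-Avidan and E. Putterman}, {\em On unbalanced difference bodies and Godbersen's conjecture}, 2025.

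\bibitem{BF} {\sc T. Bonnesen and W. Fenchel}, {\em Theorie der konvexen K\"orper}, Springer, Berlin, 1934.

\bibitem{FR} {\sc I. F\'ary and L. R\'edei}, {\em Der zentralsymmetrische Kern und die zentralsymmetrische H\"ulle von konvexen K\"orpern}, Math. Ann. {\bf 122} (1950), 205--220.

\bibitem{FK} {\sc F. Fry\v s and J. Kotrbat\'y}, {\em Around higher-order Godbersen conjectures}, arXiv:2609.08612 (2026).

\bibitem{Go} {\sc C. Godbersen}, {\em Der Satz vom Vektorbereich in R\"aumen beliebiger Dimension}, Dissertation, G\"ottingen, 1938.

\bibitem{Gr} {\sc B. Gr\"unbaum}, {\em Measures of symmetry for convex sets}, Proc. Sympos. Pure Math. {\bf 7} (1963), 233--270.

\bibitem{Ja} {\sc S. Janson}, {\em Random coverings in several dimensions}, Acta Math. {\bf 156} (1986), 83--118.

\bibitem{Ko} {\sc J. Kotrbat\'y}, {\em On a generalization of Godbersen's conjecture}, 2025.

\bibitem{KM} {\sc J. Kotrbat\'y and M. A. Mouamine}, {\em Godbersen's conjecture and the $L_p$-Rogers--Shephard inequality}, preprint, 2026.

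\bibitem{Mc} {\sc P. McMullen}, {\em Monotone translation invariant valuations on convex bodies}, Arch. Math. {\bf 55} (1990), 595--598.

\bibitem{MSW1} {\sc M. Meyer, C. Sch\"utt and E. Werner}, {\em New affine measures of symmetry for convex bodies}, Adv. Math. {\bf 228} (2011), 2920--2942.

\bibitem{MSW2} {\sc M. Meyer, C. Sch\"utt and E. Werner}, {\em Dual affine invariant points}, arXiv preprint, 2013.

\bibitem{Mo} {\sc O. Mordhorst}, {\em New results on affine invariant points}, Israel J. Math. {\bf 219} (2017), 529--548.

\bibitem{RS} {\sc C. A. Rogers and G. C. Shephard}, {\em The difference body of a convex body}, Arch. Math. {\bf 8} (1957), 220--233.

\bibitem{S70} {\sc R. Schneider}, {\em Eine Verallgemeinerung des Differenzenk\"orpers}, Monatsh. Math. {\bf 74} (1970), 258--268.

\bibitem{S00} {\sc R. Schneider}, {\em Mixed functionals of convex bodies}, Discrete Comput. Geom. {\bf 24} (2000), 527--538.

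\bibitem{SB} {\sc R. Schneider}, {\em Convex Bodies: The Brunn--Minkowski Theory}, second edition, Cambridge University Press, Cambridge, 2014.

\end{thebibliography}
\end{document}
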